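\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\providecommand{\abs}[1]{\lvert #1 \rvert}
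\providecommand{\nor}[1]{\lVert #1 \rVert}

\title[Strong solidity and actions on hyperbolic spaces]{Strong solidity up to elliptic subalgebras for groups acting on hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable group $\G$ act acylindrically or properly on a hyperbolic space, with amenable action on the boundary. We show that the normalizer of any diffuse amenable subalgebra of $L\G$ generates the direct sum of an amenable algebra and an elliptic one. For proper actions the elliptic summand vanishes, which contains Sinclair's theorem on lattices in $\SO(n,1)$ and $\SU(n,1)$. Without any assumption on the boundary action, we show that for acylindrical actions the algebra of a maximal elementary loxodromic subgroup contains every such normalizer which meets it diffusely. No approximation property of $\G$ is used.
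\end{abstract}

\maketitle

\section*{Introduction}

Ozawa and Popa \cite{OP1} isolated the following property of the free group factors, which accounts both for their primeness and for their lack of Cartan subalgebras.

\begin{defn}[Ozawa--Popa \cite{OP1}]
A finite von Neumann algebra $M$ is \textit{strongly solid} if $\NN_M(P)''$ is amenable whenever $P \subset M$ is diffuse and amenable. Here $\NN_M(P)$ is the group of unitaries of $M$ which normalize $P$.
\end{defn}

They proved it next for lattices in $\mathrm{SL}(2,\mathbb R)$ and $\mathrm{SL}(2,\C)$ \cite{OP2}, and Sinclair \cite{Si} proved it for all ICC lattices in $\SO(n,1)$ and $\SU(n,1)$. Chifan and Sinclair \cite{CS} treated hyperbolic groups and the remaining rank one lattices. Popa and Vaes \cite{PV} obtained a version for arbitrary crossed products by weakly amenable bi-exact groups, and Ioana \cite{Io} and Vaes \cite{Va} described normalizers in amalgamated free products. All these results rest in the end on the weak amenability of some group, which makes a normalizer act weakly compactly.

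Most groups acting acylindrically on a hyperbolic space are not known to be weakly amenable, and many are not. For such groups the literature controls weakly compact Cartan subalgebras \cite{BIP, OTY} and amenable subalgebras meeting the algebra of a loxodromic subgroup \cite{ACFI}. For exact relatively hyperbolic groups and for mapping class groups it also controls relative commutants \cite{CTY, Ch}. In this paper we treat arbitrary normalizers. Strong solidity itself cannot hold, as a subgroup with bounded orbits may be any countable group. So we need to say what it means for a subalgebra to stay away from the boundary.

Let $\G$ be a countable group acting isometrically on a geodesic hyperbolic space $X$, which need not be proper. Fix $o \in X$, and let $\Lambda \subset \partial X$ be the limit set of $\G o$. Let $\G$ act in a trace-preserving way on a tracial von Neumann algebra $B$ with separable predual, and put $M = B \rtimes \G$. We write $x = \sum_g x_g$, with $x_g \in Bu_g$, for the Fourier expansion of $x \in M$.

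\begin{defn}
A subalgebra $Q \subset M$ \textit{accumulates} on a compact set $C \subset \Lambda$ if
\[ \inf_{O}\ \sup_{x \in (Q)_1}\ \sum_{g \,:\, go \in O} \nor{x_g}_2^2 > 0, \]
where $O$ runs over the neighborhoods of $C$ in $X \cup \partial X$. It is \textit{elliptic} if it accumulates on no compact set.
\end{defn}

\noindent For a subgroup $\Sigma < \G$, the algebra $B \rtimes \Sigma$ is elliptic exactly when $\Sigma$ has no limit point, that is, when it has bounded orbits. Call $z \in \Lambda$ \textit{conical} if there are distinct $g_n \in \G$ and $z' \in \Lambda$ such that $g_nz \to z'$ while $g_no$ stays outside a neighborhood of $z'$. The fixed points of a loxodromic element are conical.

Our results are the following. When $B = \C$, Popa's condition $P \not\prec_M B$ just says that $P$ is diffuse.

\begin{thm}\label{thm:main1}
Suppose that $\G$ acts acylindrically or properly on $X$ and that $B$ is amenable. Let $P \subset M$ be amenable with $P \not\prec_M B$. Write $\NN_M(P)'' = Q_0 \oplus Q_1$, where $Q_0$ is amenable and $Q_1$ has no amenable direct summand.
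\begin{enumerate}
\item $Q_1$ accumulates on no compact set of conical points.
\item If $\G$ acts amenably on $\Lambda$, then $Q_1$ is elliptic.
\item If $\G$ acts amenably on $\Lambda$ and properly on $X$, then $Q_1 = 0$. In particular, $L\G$ is strongly solid.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main2}
Suppose that $\G$ acts acylindrically on $X$, and let $B$ be arbitrary. Let $E < \G$ be the stabilizer of the pair of fixed points of a loxodromic element. Let $P \subset M$ be amenable relative to $B$ with $P \not\prec_M B$, and let $Q = \NN_M(P)''$. If $Q \cap (B \rtimes E) \not\prec_M B$, then $Q \subset B \rtimes E$.
\end{thm}

A discrete subgroup of a rank one simple Lie group with finite center acts properly on the symmetric space and amenably on its boundary \cite{Zi}. Hence part (3) of Theorem \ref{thm:main1} contains the main theorem of \cite{Si}. Part (2) applies to mapping class groups acting on curve complexes \cite{Ki}, and to every acylindrically hyperbolic group acting on a suitable Cayley graph \cite{Oy}. Theorem \ref{thm:main2} extends the amenable absorption of \cite{BC, ACFI} from amenable subalgebras to their normalizers. The special case $Q = M$ is the Cartan problem of \cite[Conjecture B]{Ch}; our concern here is with subalgebras that need not be regular.

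Two questions are not settled here. We do not remove the hypothesis on $\Lambda$ in part (2), although without it Theorem \ref{thm:general} still splits the normalizer into an elliptic summand and a summand fixing a boundary map. We also do not prove that the unit ball of an elliptic algebra is uniformly concentrated on bounded subsets of $X$, which is formally stronger than ellipticity.

The plan of the proof is the one familiar for groups and, after Adams \cite{Ad}, for equivalence relations. An amenable object fixes a measure on the boundary, and there are so few such measures that the normalizer fixes one too. Measures are replaced by $P$-central states, as in the work of Boutonnet and Carderi \cite{BC}. Equivalently they are replaced by equivariant completely positive maps, which are close to the boundary realizations of Kuhn and Steger \cite{KS}. We show that these states form a norm-separable set, so that a fixed point theorem of Namioka and Phelps \cite{NP} can take the place of weak compactness.

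The difficulty is that north--south dynamics requires cutting a Fourier series according to directions in $X$, and this destroys boundedness in operator norm. Lemma \ref{lem:key} shows that one expression involving two such cuts nevertheless stays bounded. Its proof is a relative of the Cotlar identity used by Mei and Ricard \cite{MR} for free Hilbert transforms.

\section{Preliminaries}

Throughout, the action on $X$ is proper or acylindrical. Subalgebras whose normalizers we take are unital, and $\omega$ is a free ultrafilter on $\mathbb N$.

\subsection{Hyperbolic Spaces and their Boundaries}

Put $\abs{g} = d(o,go)$, and let $(g|h)$ be the Gromov product of $go$ and $ho$ at $o$. The action is \textit{proper} if the sets $\{g : \abs{g} \leq R\}$ are finite. It is \textit{acylindrical} if for each $R$ there are $L$ and $N$ such that, whenever $d(x,y) \geq L$, at most $N$ elements of $\G$ move both $x$ and $y$ by at most $R$.

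After rescaling the metric, we may assume that Gromov products in $X$ satisfy $(x|z) \geq \min\{(x|y),(y|z)\} - \delta$ with $\delta \leq \log 2$. For $g,p,q \in \G$ we have
\begin{equation}\label{eq:gromov}
\begin{gathered}
(gp|gq) = \abs{g} + (p|q) - (g^{-1}|p) - (g^{-1}|q),\\
(gp|g) = \abs{g} - (g^{-1}|p), \qquad (gp|gq) \geq (p|q) - \abs{g}.
\end{gathered}
\end{equation}
By Frink's chain construction \cite[Section 2.2]{BS} there is a metric $\rho$ on $\G$ with
\begin{equation}\label{eq:visual}
\tfrac14 e^{-(p|q)} \leq \rho(p,q) \leq e^{-(p|q)} \quad \text{for } p \neq q.
\end{equation}
The points of $\G$ are isolated, the completion is $\G \sqcup \Lambda$, and left translations are bi-Lipschitz.

Let $\CC \subset \ell^\infty\G$ be the unital $\rm C^*$-algebra generated by the left translates of the functions $\rho(\cdot,h)$, $h \in \G$. We write $(gf)(p) = f(g^{-1}p)$. The Lipschitz functions in $\CC$ form a dense invariant $\ast$-subalgebra $\CC_0$. The spectrum $Z$ of $\CC$ is a compact metrizable $\G$-space in which $\G$ is dense.

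For $f \in \CC_0$, the inequality $\abs{f(z) - f(h)} \leq \operatorname{Lip}(f)\rho(z,h)$ persists for all $z \in Z$. Therefore the completion $\G \sqcup \Lambda$ is identified, homeomorphically and equivariantly, with the Borel set $\{z \in Z : \inf_h \rho(z,h) = 0\}$.

Let $C \subset \Lambda$ be compact and nonempty. Then $\rho(\cdot,C) \in \CC_0$, and the zero set of this function in $Z$ is $C$. Put
\[ U_s = U_s(C) = \{p \in \G : \rho(p,C) \leq s\}, \qquad L_s = -\log(16 s). \]
By compactness and \eqref{eq:visual}, $U_s$ can be partitioned into finitely many \textit{cells} such that $(p|q) \geq L_s$ for $p,q$ in the same cell. This includes the case $p = q$.

\begin{lem}\label{lem:finite}
For each $R$, the set $\{k \in \G : \abs{k} \leq R,\ kU_s \cap U_s \neq \emptyset\}$ is finite for all small $s$.
\end{lem}

\begin{proof}
Only the acylindrical case needs an argument. Fix cells $A, A'$ and $p \in A$. Suppose that $\abs{k},\abs{k'} \leq R$ and that $kA$ and $k'A$ both meet $A'$. Then $l = k^{-1}k'$ satisfies $\abs{l} \leq 2R$ and $(p|lp) \geq L := L_s - 2R - 2\delta$. Let $x$ be the point at distance $L$ from $o$ on a geodesic $[o,po]$. Then $(x|lx) \geq L - 2R - 2\delta$, so $d(x,lx) \leq 6R + 4\delta$. Once $L$ is large there are only finitely many such $l$.
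\end{proof}

An invariant Borel set $Y \subset \Lambda$ is called \textit{amenable} if the action on it is amenable in the following sense. For each probability measure $\nu$ on $Y$ there are Borel maps $\mu_i : Y \to \Prob(\G)$ with
\[ \int \nor{\mu_i(gz) - g\mu_i(z)}_1 \, d\nu(z) \to 0 \quad \text{for all } g \in \G. \]
A countable union of amenable sets is amenable.

\subsection{Crossed Products and Relative Amenability}

Let $M_0 \subset M$ be the algebra of finite Fourier sums, and let $R_x$ denote right multiplication by $x$ on $L^2(M)$. For $f \in \ell^\infty\G$ put $\chi(f)x = \sum_g f(g)x_g$. The operator $\chi(f)$ commutes with $B$ and lies in the basic construction $\ip{M}{e_B}$. A subalgebra $P$ is \textit{amenable relative to $B$} if the trace $\tau$ extends to a $P$-central state on $\ip{M}{e_B}$ \cite[Theorem 2.1]{OP1}. This holds if $P$ is amenable.

We call a bounded sequence $(y_n)$ in $M$ \textit{null} if $\lim_\omega \nor{(y_n)_g}_2 = 0$ for all $g$. Null sequences are stable under adjoints and under multiplication on either side by elements of $M$. By Popa's criterion \cite{Po}, $P \not\prec_M B$ if and only if $\UU(P)$ contains a null sequence.

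\begin{lem}\label{lem:null}
Let $S$ be a bounded left $B$-linear map from $L^2(M)$ to a Hilbert space on which $B$ is represented. Let $\Sigma \subset \G$ satisfy $\sum_{g \in \Sigma}\nor{Su_g}^2 < \infty$. Then $\lim_\omega \nor{Sy_n} = 0$ for every null sequence with Fourier support in $\Sigma$.
\end{lem}

\begin{proof}
If $y = \sum_{g \in \Sigma} b_gu_g$, then $\sum_g b_gb_g^* = E_B(yy^*) \leq \nor{y}^2$. So for finite $F \subset \Sigma$,
\[ \nor{Sy} \leq \nor{S}\sum_{g \in F}\nor{y_g}_2 + \nor{y}\Big(\sum_{g \in \Sigma \setminus F}\nor{Su_g}^2\Big)^{1/2}. \qedhere \]
\end{proof}

\subsection{A Fixed Point Theorem}

\begin{thm}[Namioka--Phelps \cite{NP}]\label{thm:fixed}
Let $K$ be a nonempty, convex, weak* compact and norm-separable subset of a dual Banach space. Any group of affine weak* homeomorphisms of $K$ which are isometric for the norm has a fixed point.
\end{thm}

\begin{proof}
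We recall the argument. Let $L \subset K$ be a minimal nonempty weak* closed invariant set. Closed balls are weak* closed, so by Baire's theorem $L$ has nonempty relatively open subsets of arbitrarily small diameter. By minimality and compactness, finitely many translates of such a subset cover $L$. Thus $L$ is norm compact, and its isometry group preserves a probability measure. The barycenter of this measure is fixed.
\end{proof}

\section{Boundary Maps and Walls}

\begin{defn}
A \textit{boundary map} for $P \subset M$ is a positive linear map $\Phi : \CC \to \B(L^2(M))$ such that
\begin{enumerate}
\item $u_g\Phi(f)u_g^* = \Phi(gf)$ for all $g \in \G$ and $f \in \CC$; and
\item $\Phi(f)$ commutes with $B$ and with $R_x$ for all $x \in P$.
\end{enumerate}
\end{defn}

Necessarily $\Phi(1) = R_c$ with $0 \leq c \in P' \cap M$. If $\psi$ is a $P$-central state on $\ip{M}{e_B}$ extending $\tau$, then $\ip{\Phi(f)x}{y} = \psi(y^*\chi(f)x)$ defines a unital boundary map for $P$.

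Let $\cA = (\CC \otimes B) \rtimes \G$ be the full $\rm C^*$-crossed product, and let $\cA_0$ be the dense $\ast$-subalgebra spanned by $\CC_0M_0$. Through $\chi$, the algebra $\cA$ acts on $L^2(M)$ and on the Hilbert space ultrapower $L^2(M)^\omega$. The subspace $M_0 \subset L^2(M)$ is $\cA_0$-invariant.

The minimal Stinespring dilation of a boundary map $\Phi$ consists of a separable $\cA$-module $\HH_\Phi$ and a bounded $M_0$-linear operator $V : L^2(M) \to \HH_\Phi$. It satisfies $\Phi(f) = V^*fV$, and $\CC VL^2(M)$ is total in $\HH_\Phi$. We use this formula to extend $\Phi$ to bounded Borel functions on $Z$. We say that $\Phi$ is \textit{carried} by $Y$ if $1_Y$ acts as the identity on $\HH_\Phi$.

Two operations will be needed. Let $q$ be a central projection of the von Neumann algebra generated by $\cA$ on $\HH_\Phi$. Since $V^*\cA V$ commutes with the right action of $P$, the map $f \mapsto V^*qfV$ is a boundary map for $P$, with module $q\HH_\Phi$. We call it a \textit{part} of $\Phi$; for example, $q$ may be the indicator of an invariant Borel set. Next, if $u \in \NN_M(P)$, then $\Phi^u = R_u^*\Phi(\cdot)R_u$ is a boundary map for $P$. It has the same module as $\Phi$, with $V$ replaced by $VR_u$.

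We now describe the cuts we are going to make. Let $\G_m = \{g : m \leq \abs{g} < m+1\}$, and let $\supp f = \{p \in \G : f(p) \neq 0\}$.

\begin{defn}
Let $\alpha,\beta \in \CC_0$ take values in $[0,1]$. The pair $(\alpha,\beta)$ is \textit{admissible} if there are sets $a \supset \supp\alpha$ and $b \supset \supp\beta$ in $\G$, and constants $r$ and $N$, such that:
\begin{enumerate}
\item[(W1)] $(p|q) \leq r$ for all $p \in a$ and $q \in b$;
\item[(W2)] if $g \in a^{-1}$ and $m \leq \abs{g}$, then at most $N$ elements $h \in a^{-1} \cap \G_m$ satisfy $hb \cap (gb \cup \{g\}) \neq \emptyset$;
\item[(W3)] if $\alpha(h^{-1})\beta(k)\alpha(k^{-1}) \neq 0$, then $hk \in a^{-1}$ and $\abs{hk} > \abs{h}$.
\end{enumerate}
It is a \textit{wall} if there is an admissible pair $(\alpha',\beta')$ with $\alpha' = 1$ on $\supp\alpha$ and $\beta' = 1$ on $\supp\beta$. Walls are admissible.
\end{defn}

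The goal of this section is the following vanishing theorem. Recall that two $\cA$-modules are \textit{disjoint} if there is no nonzero bounded $\cA$-linear map between them.

\begin{thm}\label{thm:vanishing}
Let $\Phi$ be a boundary map and $(\alpha,\beta)$ a wall. Let $(x_n)$ be a bounded sequence and $(y_n)$ a null sequence in $M$. Suppose that either
\begin{enumerate}
\item $\HH_\Phi$ is disjoint from the $\cA$-submodule of $L^2(M)^\omega$ generated by $(y_n^*)$; or
\item $\Phi(1_Y) = 0$ for every amenable set $Y \subset \Lambda$.
\end{enumerate}
Then $\lim_\omega \ip{\Phi(\beta)x_n}{\chi(\alpha)y_n} = 0$.
\end{thm}

We first check that there are enough walls.

\begin{lem}\label{lem:walls}
Let $C \subset \Lambda$ be compact and $0 < t \leq 1$. There is $s > 0$ with the following property. If $\alpha,\beta \in \CC_0$ take values in $[0,1]$, one of them vanishes outside $U_s(C)$, and the other vanishes on $U_t(C)$, then $(\alpha,\beta)$ is a wall.
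\end{lem}

\begin{proof}
It suffices to prove admissibility. Indeed, we may then apply the result to $t/2$, halve the resulting $s$, and take for $\alpha',\beta'$ piecewise linear functions of $\rho(\cdot,C)$.

Put $D = \{p \in \G : \rho(p,C) \geq t/2\}$, $r = \log(4/t)$ and $R = 2r + 4\delta + 2$. By Lemma \ref{lem:finite}, choose $s_0 \leq t/4$ such that
\[ F = \{k : \abs{k} \leq R,\ kU_{s_0} \cap U_{s_0} \neq \emptyset\} \]
is finite. Choose $s$ with $16se^{2r+1} \leq s_0/2$. If $\alpha$ is the function vanishing outside $U_s$, take $(a,b) = (U_{s_0},D)$. Otherwise take $(a,b) = (D,U_s)$. In both cases (W1) follows from \eqref{eq:visual}.

In the situation of (W3), one of $k^{\pm1}$ lies in $U_s$, so $\abs{k} \geq L_s > 2r$. Hence $\abs{hk} \geq \abs{h} + \abs{k} - 2r > \abs{h}$. Also $(k^{-1}h^{-1}|k^{-1}) \geq L_s - r$, so $(hk)^{-1}$ is within $s_0/2$ of $k^{-1} \in \supp\alpha$. It therefore lies in $a$.

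Let $g,h$ be as in (W2). By \eqref{eq:gromov} we have $(gq|g) \geq m - r$ and $(hq|h) \geq m - r$ for all $q \in b$. It follows that $(g|h) \geq m - r - \delta$. So any two such elements $h,h'$ satisfy $(h|h') \geq m - r - 2\delta$, whence $\abs{h^{-1}h'} \leq R$.

If $a = U_{s_0}$, then $h^{-1}h'$ sends $h'^{-1} \in a$ to $h^{-1} \in a$. So $h^{-1}h' \in F$, and (W2) holds with $N = \abs{F}$.

Now let $b = U_s$. For the same reason, at most $\abs{F}$ of the elements $h$ satisfy $g \in hb$. Fix a cell $A$ of $b$ and $q_0 \in A$, and suppose that $gq = hq'$ with $q \in A$ and $q' \in b$. By \eqref{eq:gromov},
\[ (q'|h^{-1}gq_0) \geq (gq|gq_0) - \abs{h} \geq \abs{g} - \abs{h} + L_s - 2r \geq L_s - 2r - 1. \]
Thus $gq_0 \in hU_{s_0}$. This leaves at most $\abs{F}$ elements $h$ for each of the finitely many cells.
\end{proof}

For an admissible pair $(\alpha,\beta)$ we put
\[ w_g = \alpha(g^{-1})\, g\beta \in \CC_0, \qquad g \in \G. \]
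One should think of $w_g(z)$ as indicating that the $g$-translate of the wall separates $o$ from $z$. By (W2), each $p \in \G$ lies in $gb$ for at most $N$ elements $g \in a^{-1} \cap \G_m$. In particular $\sum_{g \in \G_m} w_g \leq N$. Inequalities of this kind pass from $\G$ to $Z$ by density.

\begin{lem}\label{lem:summable}
Let $(\alpha,\beta)$ be admissible.
\begin{enumerate}
\item For $f \in \CC_0$ and $k \in \G$, the functions $\sum_g \abs{f - f(g)}\,w_g$ and $\sum_g \abs{k^{-1}w_{kg} - w_g}$ are bounded.
\item $Y = \{z \in Z : \sum_g w_g(z) = \infty\}$ is an amenable subset of $\Lambda$.
\end{enumerate}
Moreover, some amenable subset of $\Lambda$ contains all conical points.
\end{lem}

\begin{proof}
(1) If $w_g(p) \neq 0$, then $(p|g) \geq \abs{g} - r$, so
\begin{equation}\label{eq:shadow}
\rho(p,g) \leq e^{r - \abs{g}}.
\end{equation}
This bounds the first sum by a geometric series. For the second,
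\[ w_{kg}(kp) - w_g(p) = \big(\alpha(g^{-1}k^{-1}) - \alpha(g^{-1})\big)\beta(g^{-1}p), \]
which is $O(e^{\abs{k} - \abs{g}})$ because $(g^{-1}k^{-1}|g^{-1}) \geq \abs{g} - \abs{k}$. It vanishes unless $w_g(p)$ or $w_{kg}(kp)$ is nonzero, and this happens for boundedly many $g$ in each $\G_m$.

(2) By (1), $Y$ is invariant. If $z \in Y$, then $w_g(z) > 0$ for some $g$ with $\abs{g}$ arbitrarily large, so $z \in \Lambda$ by \eqref{eq:shadow}. Let $\nu_n(z) = \sum_{\abs{g} \leq n} w_g(z)\delta_g \in \ell^1\G$. For each $k$, part (1) and the bound on each $\G_m$ show that $\nor{\nu_n(kz) - k\nu_n(z)}_1$ is bounded in $n$ and $z$. On $Y$ we have $\nor{\nu_n(z)}_1 \to \infty$. So the normalized maps are asymptotically equivariant at every point of $Y$.

For the last assertion, let $t \in \{1,\frac12,\frac13,\dots\}$ and $z'' \in \Lambda$. By Lemma \ref{lem:walls} there is a wall with $\alpha = 1$ outside $U_{2t}(\{z''\})$ and $\beta = 1$ on an open ball about $z''$ of radius at most $t$. For each $t$, countably many of these balls cover $\Lambda$, and we keep the corresponding walls. Suppose that $g_nz \to z'$ and $\rho(g_n,z') > 3t$ for all $n$. Then one of these walls has $\alpha(g_n)\beta(g_nz) = 1$ for all large $n$, so $z$ lies in its set $Y$.
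\end{proof}

Fix an admissible pair and a boundary map $\Phi$ with $\Phi(1) \leq 1$. For $y \in M_0$ and $x \in M$ put
\[ \tilde y = \sum_g \alpha(g^{-1})y_g, \qquad \Xi(y,x) = \tilde y\,\beta\, Vx = \sum_g w_g\, y_g Vx \in \HH_\Phi. \]
Since $\tilde y^* = \chi(\alpha)y^*$, we have
\begin{equation}\label{eq:pairing}
\ip{\Xi(y,x)}{V1} = \ip{\Phi(\beta)x}{\chi(\alpha)y^*}.
\end{equation}
We have no control of the operator norm of $\tilde y$. The next lemma is the substitute.

\begin{lem}\label{lem:key}
There is a constant $K$, depending only on $(\alpha,\beta)$, such that $\nor{\Xi(y,x)} \leq K\nor{y}\nor{x}$, where the norms on the right are those of $M$.
\end{lem}

\begin{proof}
Let $\nor{x},\nor{y} \leq 1$ and put $\xi_g = y_gVx$. Then $\nor{\xi_g} \leq \nor{y_g}_2$, so $\sum_g\nor{\xi_g}^2 \leq 1$, and
\[ \nor{\Xi(y,x)}^2 = \sum_{g,h}\ip{w_gw_h\xi_g}{\xi_h}. \]
We compare this with a sum in which only one of the two copies of $y$ is cut. Put
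\[ \theta(k) = \beta(k)\alpha(k^{-1}), \qquad w_{g,h} = \alpha(h^{-1})\,\theta(h^{-1}g)\, g\beta, \]
and $S = \sum_{g,h}\ip{w_{g,h}\xi_g}{\xi_h}$. Substituting $g = hk$ gives
\[ S = \sum_{h,k}\alpha(h^{-1})\theta(k)\ip{y_h^*y_{hk}\,\beta Vx}{Vx} = \ip{y'\,\Phi(\beta)x}{x}, \]
where $y' = \chi(\theta)(\tilde y^*y) \in M_0$. Hence
\[ \abs{S} \leq \nor{y'^*x}_2 \leq \nor{y'}_2 \leq \nor{\tilde y^*y}_2 \leq \nor{\tilde y}_2 \leq 1. \]
By (W3), $w_{g,h} = 0$ unless $\abs{h} < \abs{g}$. Setting $d_{g,h} = w_gw_h - w_{g,h}$, we obtain
\begin{equation}\label{eq:error}
\big\lvert\, \nor{\Xi(y,x)}^2 - 2\operatorname{Re}S \,\big\rvert \leq 2\sum_{\abs{h} \leq \abs{g}} \nor{\xi_g}\,\nor{d_{g,h}\xi_h}.
\end{equation}

Let $\abs{h} \leq \abs{g}$. By (W3) again, $d_{g,h} = 0$ unless $g,h \in a^{-1}$ and $hb \cap (gb \cup \{g\}) \neq \emptyset$. In that case $d_{g,h}$ is supported on $gb$. For $q \in b$ and $k = h^{-1}g$ we have
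\[ d_{g,h}(gq) = \alpha(h^{-1})\beta(q)\big(\alpha(g^{-1})\beta(kq) - \alpha(k^{-1})\beta(k)\big). \]
By \eqref{eq:gromov},
\begin{align*}
(kq|k) &\geq (gq|g) - \abs{h} \geq \abs{g} - \abs{h} - r,\\
(k^{-1}|g^{-1}) &= \abs{g} - (g|h) \geq \abs{g} - \abs{h}.
\end{align*}
Since $\alpha$ and $\beta$ are Lipschitz, there is a constant $K_1$ with $\abs{d_{g,h}} \leq K_1e^{l-m}1_{gb}$ for $g \in \G_m$ and $h \in \G_l$.

Fix $l \leq m$. For each $g \in \G_m$, at most $N$ elements $h \in \G_l$ contribute to \eqref{eq:error}, by (W2). For each $h \in \G_l$, the sum of $d_{g,h}^2$ over the contributing $g \in \G_m$ is at most $NK_1^2e^{2(l-m)}$. Put $c_m^2 = \sum_{g \in \G_m}\nor{\xi_g}^2$. By the Cauchy--Schwarz inequality, the sum in \eqref{eq:error} is at most
\[ NK_1\sum_{l \leq m}e^{l-m}c_lc_m \leq 2NK_1\sum_m c_m^2 \leq 2NK_1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
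We may assume that $\Phi(1) \leq 1$ and $\nor{x_n} \leq 1$. By Kaplansky's density theorem we may also assume that $t_n = y_n^*$ lies in $M_0$. By Lemma \ref{lem:key}, the weak limit
\[ \zeta = \lim_\omega \Xi(t_n,x_n) \in \HH_\Phi \]
exists. In view of \eqref{eq:pairing}, we must show that $\ip{\zeta}{V1} = 0$.

Assume (2). Each term $w_g(t_n)_gVx_n$ tends to $0$ in norm. So for every finite $F \subset \G$, the vector $\zeta$ is fixed by the indicator of $\bigcup_{g \notin F}\{z : w_g(z) > 0\}$. It is therefore fixed by the indicator of the set of $z$ with $w_g(z) > 0$ for infinitely many $g$. Let $(\alpha',\beta')$ be as in the definition of a wall. Then $w_g' = 1$ wherever $w_g > 0$, so this set lies in the amenable set attached to $(\alpha',\beta')$ by Lemma \ref{lem:summable}. Hence $\zeta = 0$.

Assume (1). We claim that for $T \in \cA_0$,
\begin{equation}\label{eq:module}
\Xi(Ts_n,x_n) - T\,\Xi(s_n,x_n) \to 0 \quad \text{weakly along } \omega
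\end{equation}
whenever $(s_n)$ is a $\nor{\cdot}_2$-bounded sequence in $M_0$ with $\lim_\omega\nor{(s_n)_g}_2 = 0$ for all $g$. The algebra $\cA_0$ preserves this class of sequences, so it is enough to consider generators.

For $T \in B$ the difference is zero. For $T = f \in \CC_0$ it equals $\sum_g d_g(s_n)_gVx_n$ with $d_g = (f(g) - f)w_g$. For $T = u_k$ it equals $u_k$ times the same expression with $d_g = k^{-1}w_{kg} - w_g$. In both cases $\sum_g\abs{d_g}^2$ is bounded by Lemma \ref{lem:summable}. Thus for $\xi \in \HH_\Phi$ the family $(\nor{\bar d_g\xi})_g$ is square summable, and
\[ \Big\lvert \sum_g \ip{d_g(s_n)_gVx_n}{\xi} \Big\rvert \leq \sum_g \nor{(s_n)_g}_2\,\nor{\bar d_g\xi} \to 0. \]
This proves the claim.

Let $\eta = (t_n) \in L^2(M)^\omega$. By \eqref{eq:module} and \eqref{eq:pairing},
\[ \abs{\ip{T\zeta}{V1}} = \lim_\omega\, \abs{\ip{\Xi(Tt_n,x_n)}{V1}} \leq \nor{T\eta} \quad \text{for all } T \in \cA_0. \]
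By disjointness, the projection $1 \oplus 0$ on $\HH_\Phi \oplus \overline{\cA\eta}$ lies in the strong closure of $\cA_0$. So there are $T_i \in \cA_0$ with $T_i\zeta \to \zeta$ and $T_i\eta \to 0$, and $\ip{\zeta}{V1} = 0$.
\end{proof}

\section{Proofs of Main Theorems}

Both theorems follow from the next result, in which $B$ is arbitrary. Let $\YY$ denote either the family of amenable subsets of $\Lambda$ or the family of all invariant Borel subsets of $\Lambda$.

\begin{thm}\label{thm:general}
Let $P \subset M$ be amenable relative to $B$ with $P \not\prec_M B$, and let $Q = \NN_M(P)''$. There is a projection $p \in \ZZ(Q)$ such that:
\begin{enumerate}
\item $Q$ has a boundary map $\Phi$ with $\Phi(1) = R_{1-p}$ which is carried by a member of $\YY$;
\item $Qp$ accumulates on no compact subset of a member of $\YY$;
\item if the action on $X$ is proper and $\Lambda \in \YY$, then $p = 0$.
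\end{enumerate}
\end{thm}

\begin{proof}
Fix a null sequence $(v_n)$ in $\UU(P)$. Let $\KK \subset L^2(M)^\omega$ be the closed $\cA$-submodule generated by the vectors $(xv_n)$ and $(v_n^*x)$, $x \in M$. It is separable, since $\CC$ and $L^2(M)$ are. Define an isometry $W : L^2(M) \to \KK$ by $Wx = (xv_n)$, and put $\Psi(f) = W^*fW$. Then $\Psi$ is a unital boundary map for $\C1$, and $\HH_\Psi \subset \KK$.

Call a boundary map $\Phi$ for $P$ \textit{negligible} if $\Phi(1_Y) = 0$ for all $Y \in \YY$. Let $p \in P' \cap M \subset Q$ be the supremum of the supports of the elements $c$ such that $R_c = \Phi(1)$ for some negligible $\Phi$. If $\Phi$ is negligible, so is $\Phi^u$ for each $u \in \NN_M(P)$. Hence $p \in \ZZ(Q)$.

\medskip
\noindent\textit{Step 1. Let $\Phi = V^*(\cdot)V$ be a boundary map for $P$ which is negligible, or whose module is disjoint from $\KK$. Then}
\begin{equation}\label{eq:line}
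\Phi(\beta)R_x\Psi(\alpha) = 0 \quad \textit{for all walls } (\alpha,\beta) \textit{ and all } x \in Q.
\end{equation}
\textit{Moreover, $T = VW^* : \HH_\Psi \to \HH_\Phi$ satisfies $1_CT = T1_C$ for every compact $C \subset \Lambda$.}

For $x',x'' \in M$, the operator $\Phi(\beta)$ commutes with $R_{v_n}$, so Theorem \ref{thm:vanishing} gives
\[ \ip{\Phi(\beta)x'}{\Psi(\alpha)x''} = \lim_\omega \ip{\Phi(\beta)(x'v_n)}{\chi(\alpha)(x''v_n)} = 0. \]
This is \eqref{eq:line} for $x = 1$. Applying it to $\Phi^u$ gives \eqref{eq:line} for $x = u \in \NN_M(P)$. The general case follows by linearity and weak continuity.

Multiplying the two functions of a wall by $[0,1]$-valued elements of $\CC_0$ produces a wall, and such elements span $\CC_0$. By minimality of the two dilations, we get $\beta T\alpha = 0$ for every wall. By Lemma \ref{lem:walls}, there is a wall with $\beta = 1$ on $C$ and $\alpha = 1$ wherever $\rho(\cdot,C) \geq 2t$. Letting $t \to 0$ gives $1_CT(1 - 1_C) = 0$. Exchanging the roles of $\alpha$ and $\beta$ gives $(1 - 1_C)T1_C = 0$.

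\medskip
\noindent\textit{Step 2. If a boundary map $\Phi$ for $P$ is carried by $\Lambda$ and $\HH_\Phi$ is disjoint from $\KK$, then $\Phi = 0$.}

By Step 1 and inner regularity, $1_AT = T1_A$ for every Borel set $A \subset \Lambda$. In particular $T = 1_\Lambda T = T1_\Lambda$, and so $fT = Tf$ for all $f \in \CC$. As $T$ is also $M_0$-linear, it is $\cA$-linear. By disjointness $T = 0$, and $V = TW = 0$.

\medskip
\noindent\textit{Step 3. Proof of \textup{(1)}.}

Let $K$ be the set of boundary maps $\Phi$ for $P$ with $\Phi(1) = R_{1-p}$. It is convex, compact for pointwise weak convergence, and invariant under $\NN_M(P)$. It is nonempty, because we may compress a unital boundary map by $R_{1-p}$. For $\Phi \in K$ define $\psi_\Phi \in \cA^*$ by $\psi_\Phi(S) = \ip{SV1}{V1}$. Since
\[ \psi_\Phi(y^*fx) = \ip{\Phi(f)x}{y} \quad \text{for } x,y \in M_0, \]
this identifies $K$ with a weak* compact convex subset of $\cA^*$.

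The action of $\NN_M(P)$ on $K$ is isometric. Indeed, given $u \in \NN_M(P)$, Kaplansky's density theorem provides contractions $u_i$ in the $\rm C^*$-subalgebra of $\cA$ generated by $M_0$ whose images in $M$ tend to $u$ in $\nor{\cdot}_2$. Then
\[ \psi_{\Phi^u}(S) = \ip{SVu}{Vu} = \lim_i\psi_\Phi(u_i^*Su_i) \quad \text{for all } \Phi \in K. \]
So $u$ does not increase distances, and neither does $u^*$.

Next, $K$ is norm separable. Let $\Phi \in K$. As $\YY$ is closed under countable unions, there is $Y \in \YY$ such that the part of $\Phi$ on $Z \setminus Y$ is negligible. Its value at $1$ is $R_c$, where $c \leq 1 - p$ and $c$ is supported under $p$. So this part vanishes, and $\Phi$ is carried by $Y$. By Step 2, the part of $\Phi$ disjoint from $\KK$ vanishes as well. Thus $\HH_\Phi$ embeds in a multiple of $\KK$, and $\psi_\Phi$ is given by a trace class operator on $\KK$. Since $\KK$ is separable and does not depend on $\Phi$, the claim follows.

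By Theorem \ref{thm:fixed}, some $\Phi \in K$ satisfies $\Phi^u = \Phi$ for all $u \in \NN_M(P)$. This is a boundary map for $Q$, and we have just seen that it is carried by a member of $\YY$.

\medskip
\noindent\textit{Step 4. Proof of \textup{(2)}.}

Taking a countable sum, choose a negligible $\Phi$ with $\Phi(1) = R_c$, where $0 \leq c \leq 1$ has support $p$. Let $C$ be a compact subset of a member of $\YY$. Then $1_C$ vanishes on $\HH_\Phi$, so $T1_C = 0$ by Step 1. Hence $R_c\Psi(1_C) = V^*T1_CW = 0$, and $\Psi(1_C)$ annihilates the vector $p \in L^2(M)$.

Suppose that $Qp$ accumulates on $C$. Then there are $\kappa > 0$ and $x_n \in (Qp)_1$ with $\nor{\chi(1_{U_{1/n}})x_n}_2^2 \geq \kappa$. Choose a bounded Borel function $d \in Qp$ of $c$ with $\nor{p - dc}_2 \leq \kappa/2$, and let $\e > 0$.

Choose $t$ so small that some $\alpha \in \CC_0$, with values in $[0,1]$ and vanishing on $U_t$, satisfies $\nor{\Psi(1-\alpha)p}_2 \leq \e$. By Lemma \ref{lem:walls}, choose $\beta$ equal to $1$ on some $U_s$ such that $(\alpha,\beta)$ is a wall. Every $x \in Qp$ equals $R_xp$, so \eqref{eq:line} gives
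\begin{equation}\label{eq:near}
\nor{\Phi(\beta)x}_2 = \nor{\Phi(\beta)R_x\Psi(1-\alpha)p}_2 \leq \e\nor{x}.
\end{equation}

Applying the conditional expectation from $M^\omega$ onto $B^\omega \rtimes \G$, write $x_n = x_n' + y_n$ with $(x_n') \in B^\omega \rtimes \G$ and $(y_n)$ null. For $\alpha' \in \CC_0$ we have
\[ \lim_\omega\nor{\chi(\alpha')x_n'}_2^2 = \sum_g\abs{\alpha'(g)}^2\lim_\omega\nor{(x_n)_g}_2^2. \]
So we can choose $\alpha'$, equal to $1$ on some $U_{s'}$, such that this sum is at most $\e^2$ and $(\alpha',1-\beta)$ is a wall. Theorem \ref{thm:vanishing}, applied to $(y_n)$, yields
\begin{equation}\label{eq:far}
\lim_\omega\, \abs{\ip{\Phi(1-\beta)(x_nd)}{\chi(\alpha')x_n}} \leq \e\nor{d}.
\end{equation}
Now $\Phi(1)(x_nd) = x_ndc$ is within $\kappa/2$ of $x_n$. Adding \eqref{eq:near} and \eqref{eq:far}, we find
\[ \kappa \leq \lim_\omega\ip{x_n}{\chi(\alpha')x_n} \leq \kappa/2 + 2\e\nor{d}. \]
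This is absurd for small $\e$.

\medskip
\noindent\textit{Step 5. Proof of \textup{(3)}.}

We first construct an equivariant Borel map $\mu : Z \setminus \Lambda \to \Prob(\G)$. For $z \in \G$ let $\mu(z) = \delta_z$. For $z \notin \G \sqcup \Lambda$ put
\[ \sigma_z(k) = \inf_h\rho(k^{-1}z,h) > 0, \]
so that $\sigma_{gz}(gk) = \sigma_z(k)$. If $h \in \G$ is close enough to $z$ in $Z$, then $\rho(h,k) \geq \sigma_z(1)/2$. By \eqref{eq:gromov} and \eqref{eq:visual}, this gives $\rho(k^{-1}h,k^{-1}) \leq 2e^{-\abs{k}}/\sigma_z(1)$. Hence $\sigma_z(k) \leq 2e^{-\abs{k}}/\sigma_z(1)$. By properness, $\sigma_z$ attains its maximum on a finite set, and we let $\mu(z)$ be the uniform measure on that set.

Let $\Phi$ be negligible, so that it is carried by $Z \setminus \Lambda$. Put $D = \Phi(f)$, where $f(z)$ is the mass which $\mu(z)$ gives to the identity. Then $D$ commutes with $B$ and with each $R_{v_n}$, and $\sum_gu_gDu_g^* = \Phi(1)$. In particular $\sum_g\nor{D^{1/2}u_g}_2^2 < \infty$. By Lemma \ref{lem:null},
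\[ \nor{D^{1/2}x}_2 = \lim_\omega\nor{D^{1/2}(xv_n)}_2 = 0 \quad \text{for all } x \in M. \]
So $D = 0$, $\Phi(1) = 0$, and $p = 0$.
\end{proof}

It remains to deduce amenability from the existence of a boundary map. We use Zimmer's averaging argument on the commutant, which avoids any appeal to exactness.

\begin{lem}\label{lem:amenable}
Suppose that $B$ is amenable. Let $\Phi$ be a boundary map for $Q \subset M$ which is carried by an amenable set, with $\Phi(1) = R_q$ for a projection $q \in \ZZ(Q)$. Then $Qq$ is amenable.
\end{lem}

\begin{proof}
The algebra $B$ acts normally on $\HH_\Phi$, so its commutant is injective. Averaging over the abelian group $\UU(\CC)$ shows that $\DD = B' \cap \CC'$ is injective too. Let $\nu$ be a probability measure in the spectral measure class of $\CC$ on $\HH_\Phi$, and let $\mu_i$ be the corresponding asymptotically equivariant maps. Write $\mu_i^g(z) = \mu_i(z)(g)$ and put
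\[ E_i(S) = \sum_g \mu_i^g\, u_gSu_g^*, \qquad S \in \DD. \]
These are unital completely positive maps on $\DD$ which fix $\cA'$. The functions $\mu_i^g$ are central in $\DD$, so asymptotic equivariance gives $u_kE_i(S)u_k^* - E_i(S) \to 0$ weakly for each $k$. A cluster point of $(E_i)$ is thus a conditional expectation onto $\cA'$. Hence $\cA'$ and $\cA''$ are injective.

The partial isometry $V$ identifies the left $M_0$-module $L^2(M)q$ with a reducing subspace for $M_0$ in $\HH_\Phi$. Restriction to this subspace is a normal homomorphism of the von Neumann algebra $M_0'' \subset \cA''$, so it is an isomorphism on a central summand. We obtain a $\ast$-homomorphism $j : M \to \cA''$ with $j(x)V = Vx$.

For $S \in \cA''$, the operator $V^*SV$ commutes with the right action of $Q$. Its compression to $L^2(Qq)$ is therefore an element $\Theta(S) \in Qq$. We have $\Theta(j(x)) = x$ for $x \in Qq$. So the identity of $Qq$ factors through an injective algebra by completely positive contractions, and $Qq$ is injective.
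\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Apply Theorem \ref{thm:general} with $\YY$ the family of amenable sets. By Lemma \ref{lem:amenable}, $Q(1-p)$ is amenable, so $Q_1 \subset Qp$. The conical points lie in an amenable set by Lemma \ref{lem:summable}, which gives (1). If $\Lambda$ is amenable, then $Qp$ is elliptic, which gives (2). If in addition the action is proper, then $p = 0$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $C$ be the pair of fixed points of the loxodromic element $\gamma$. By acylindricity, $\langle\gamma\rangle$ has finite index in $E$, and $hC \cap C = \emptyset$ for $h \notin E$; see \cite[Proposition 6]{BF} and \cite[Lemma 6.5]{DGO}. In particular, for each $k \in \G$ and $s > 0$, all but finitely many elements of $Ek$ lie in $U_s(C)$.

Let $(v_n)$ be a null sequence of unitaries in $Q \cap (B \rtimes E)$. Let $p$ and $\Phi$ be given by Theorem \ref{thm:general}, with $\YY$ the family of all invariant Borel subsets of $\Lambda$. Approximating $p$ by elements of $M_0$, we see that $\lim_\omega\nor{\chi(1_{U_s})(v_np)}_2^2 = \tau(p)$ for all $s > 0$. Since $Qp$ is elliptic, $p = 0$. Thus $\Phi$ is a unital boundary map for $Q$.

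Let $t > 0$. Only finitely many $k \in E$ send some point of $\G \setminus U_t$ into $\G \setminus U_t$. Indeed, let $h \notin U_t$ and $k^{\pm1} \in U_{t/2}$. Then $(kh|k) \geq \abs{k} - \log(2/t)$ by \eqref{eq:gromov}, so $kh \in U_t$ as soon as $\abs{k}$ is large. Consequently, if $\beta \in \CC$ is real and vanishes on $U_t$, then $\sum_{k \in E}(k^{-1}\beta)^2$ is bounded, and
\[ \sum_{k \in E}\nor{\beta Vu_k}^2 = \sum_{k \in E}\nor{(k^{-1}\beta)V1}^2 < \infty. \]
Since $\Phi(\beta^2)$ commutes with $R_{v_n}$, Lemma \ref{lem:null} gives
\[ \nor{\beta V1} = \lim_\omega\nor{\beta Vv_n} = 0. \]
Letting $t \to 0$, we conclude that $1_CV1 = V1$.

For $y \in Bu_h$ we now have $\Phi(1_C)y = y\,\Phi(1_{h^{-1}C})1$. This equals $y$ if $h \in E$ and $0$ otherwise. So $\Phi(1_C)$ is the orthogonal projection onto $L^2(B \rtimes E)$. For $x \in Q$ it follows that $\Phi(1_C)x = R_x\Phi(1_C)1 = x$, that is, $x \in B \rtimes E$.
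\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} S. Adams, \textit{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology \textbf{33} (1994), 785--798.

\bibitem{ACFI} J. F. Ariza Mejia, I. Chifan, A. Fernandez Quero and A. Ioana, \textit{Amenable absorption in von Neumann algebras of hyperbolic groups}, arXiv:2606.10105.

\bibitem{BF} M. Bestvina and K. Fujiwara, \textit{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002), 69--89.

\bibitem{BC} R. Boutonnet and A. Carderi, \textit{Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups}, Geom. Funct. Anal. \textbf{25} (2015), 1688--1705.

\bibitem{BIP} R. Boutonnet, A. Ioana and J. Peterson, \textit{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 445--482.

\bibitem{BS} S. Buyalo and V. Schroeder, \textit{Elements of asymptotic geometry}, European Mathematical Society, 2007.

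\bibitem{Ch} I. Chifan, \textit{Structural results for von Neumann algebras arising from some classes of acylindrically hyperbolic groups}, arXiv:2612.25591.

\bibitem{CS} I. Chifan and T. Sinclair, \textit{On the structural theory of $\rm II_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 1--33.

\bibitem{CTY} I. Chifan, K. Toyosawa and Z. Yang, \textit{Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \textit{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no. 1156.

\bibitem{Io} A. Ioana, \textit{Cartan subalgebras of amalgamated free product $\rm II_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 71--130.

\bibitem{Ki} Y. Kida, \textit{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no. 916.

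\bibitem{KS} M. G. Kuhn and T. Steger, \textit{Monotony of certain free group representations}, J. Funct. Anal. \textbf{179} (2001), 1--17.

\bibitem{MR} T. Mei and \'E. Ricard, \textit{Free Hilbert transforms}, Duke Math. J. \textbf{166} (2017), 2153--2182.

\bibitem{NP} I. Namioka and R. R. Phelps, \textit{Banach spaces which are Asplund spaces}, Duke Math. J. \textbf{42} (1975), 735--750.

\bibitem{OTY} D. Osin, K. Toyosawa and Z. Yang, \textit{A paradoxical route from hyperbolic geometry to proper proximality}, arXiv:2609.21896.

\bibitem{Oy} K. Oyakawa, \textit{Hyperfiniteness of boundary actions of acylindrically hyperbolic groups}, arXiv:2307.09790.

\bibitem{OP1} N. Ozawa and S. Popa, \textit{On a class of $\rm II_1$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem{OP2} N. Ozawa and S. Popa, \textit{On a class of $\rm II_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. \textbf{132} (2010), 841--866.

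\bibitem{Po} S. Popa, \textit{Strong rigidity of $\rm II_1$ factors arising from malleable actions of w-rigid groups, I}, Invent. Math. \textbf{165} (2006), 369--408.

\bibitem{PV} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.

\bibitem{Si} T. Sinclair, \textit{Strong solidity of group factors from lattices in $\SO(n,1)$ and $\SU(n,1)$}, J. Funct. Anal. \textbf{260} (2011), 3209--3221.

\bibitem{Va} S. Vaes, \textit{Normalizers inside amalgamated free product von Neumann algebras}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 695--721.

\bibitem{Zi} R. J. Zimmer, \textit{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
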